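\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Quasiregular ellipticity from maps of uniformly positive degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed $n$-manifold admits a map of bounded length distortion from $\R^n$, and is therefore quasiregularly elliptic, as soon as it admits a Lipschitz map from $\R^n$ of uniformly positive degree at large scales. The map need not be periodic, and the fundamental group is arbitrary, except that we exclude $4$-manifolds whose group is virtually $\Z^4$. With this exception, BLD-ellipticity is a homotopy invariant and is preserved by products and by maps of non-zero degree. The proof is based on the fact that a positive total degree forces a positive degree along every fiber of the lifted map.
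\end{abstract}

\maketitle

\section{Introduction}

A continuous $W^{1,n}_{\mathrm{loc}}$-map $f$ between oriented Riemannian $n$-manifolds is \emph{quasiregular} if $\|Df\|^n\le KJ_f$ almost everywhere for some $K$. It has \emph{bounded length distortion} (BLD) if it is Lipschitz and $J_f\ge c>0$ almost everywhere; see \cite{MV} for equivalent definitions. BLD-maps are quasiregular. Throughout, a \emph{closed} manifold is smooth, compact, connected, oriented and without boundary. A closed $n$-manifold $M$ is \emph{quasiregularly elliptic} if there is a non-constant quasiregular map $\R^n\to M$, and \emph{BLD-elliptic} if there is a BLD-map $\R^n\to M$.

Our main result is that the pointwise condition on the Jacobian may be replaced by a condition on its averages. We say that a Lipschitz map $F\colon\R^n\to M$ has \emph{uniformly positive degree} if, for some $R>0$,
\begin{equation}\label{eq:cubes}
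\inf_{x\in\R^n}\int_{x+[0,R]^n}F^*\vol_M>0 .
\end{equation}
Such a map may fold, and it may be constant on open sets.

\begin{thm}\label{thm:main}
Let $M$ be a closed $n$-manifold, $n\ge2$. If $n=4$, assume that $\pi_1(M)$ is not virtually $\Z^4$. Then $M$ is BLD-elliptic if and only if there is a Lipschitz map $\R^n\to M$ of uniformly positive degree. In particular, a manifold admitting such a map is quasiregularly elliptic.
\end{thm}

Condition \eqref{eq:cubes} survives operations which destroy quasiregularity. This gives the following.

\begin{cor}\label{cor:main}
Let $M$ and $N$ be closed manifolds, and let $M$ be BLD-elliptic.
\begin{enumerate}
\item Suppose that there is a map $M\to N$ of non-zero degree, and that $N$ is not a $4$-manifold with $\pi_1(N)$ virtually $\Z^4$. Then $N$ is BLD-elliptic. In particular, with this exception, BLD-ellipticity depends only on the homotopy type.
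\item If $N$ is BLD-elliptic, then so is $M\times N$.
\end{enumerate}
\end{cor}

The obstructions to quasiregular ellipticity have been studied extensively. Bonk and Heinonen \cite{BH} bounded the cohomology in terms of $n$ and $K$. Kangasniemi \cite{K1} obtained the sharp bound $\dim H^k(M;\R)\le\binom nk$ for manifolds carrying non-injective uniformly quasiregular self-maps, and Prywes \cite{Pr} obtained it for all quasiregularly elliptic manifolds. Heikkil\"a and Pankka \cite{HP} then embedded $H^*(M;\R)$ into $\wedge^*\R^n$. The fundamental group is virtually abelian, by Le Donne and Pankka \cite{LP} in the BLD case and by Manin and Prywes \cite{MP} in general.

Much less is known about existence. Piergallini and Zuddas \cite{PZ} constructed branched coverings from $T^4$ onto the standard simply connected $4$-manifolds allowed by \cite{HP}. Manin and Prywes \cite{MP} point out that the known examples all factor through tori, and that quasiregular ellipticity is only known to be invariant under PL homeomorphisms. By contrast, Gromov's \emph{elliptic} manifolds \cite[2.41]{Gr}, those admitting a Lipschitz map $F\colon\R^n\to M$ with
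\begin{equation}\label{eq:gromov}
\limsup_{R\to\infty}R^{-n}\int_{B(0,R)}F^*\vol_M>0,
\end{equation}
can be constructed by homotopy theory \cite{BGM}. Gromov suggested that such maps might be improved to quasiregular ones; see the discussion in \cite{MP}.

Theorem \ref{thm:main} makes this improvement for maps satisfying the uniform version \eqref{eq:cubes} of \eqref{eq:gromov}. For a BLD conclusion, \eqref{eq:cubes} is also necessary. We do not decide what follows from \eqref{eq:gromov} alone, and Corollary \ref{cor:main} says nothing when $M$ is only assumed to be quasiregularly elliptic.

\subsection{Domains of polynomial growth}

The proof does not use the linear structure of $\R^n$. Let $X$ be a connected oriented combinatorial $n$-manifold without boundary and of bounded valence, with the path metric in which every simplex is standard. We say that a space has \emph{growth order $d$} if its balls of radius $r\ge1$ have volume comparable to $r^d$, uniformly in the center. A Lipschitz map $F$ from $X$ to $M$, or to the universal cover $\widetilde M$, has \emph{uniformly positive degree} if there are $c,C>0$ such that
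\begin{equation}\label{eq:pos}
\int_X\eta\,F^*\vol\ \ge\ c\int_X\eta-C\int_X|\nabla\eta|
\end{equation}
for all compactly supported Lipschitz functions $\eta\ge0$. For $X=\R^n$ this is equivalent to \eqref{eq:cubes}.

\begin{thm}\label{thm:general}
Let $n\ge4$ and let $M$ be a closed $n$-manifold. Suppose that $X$ has growth order $d$ and that $\widetilde M$ has growth order $k<d$. Then every Lipschitz map $X\to\widetilde M$ of uniformly positive degree is at bounded distance from a piecewise linear BLD-map.
\end{thm}

For example, $X$ may be the universal cover of a nilmanifold.

\subsection{Sketch of the proof of Theorem \ref{thm:general}}

We first approximate the map by one which embeds every simplex, with either orientation. When $\widetilde M$ is not compact, the total degree on a large ball does not directly show that there are more positive than negative sheets over a given point. We prove that this is nevertheless so: every thickened fiber has growth order $d-k$, and it splits into bounded clusters of large positive degree.

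Next we cut the negative simplices into small bricks and cancel each brick against a piece of a positive simplex in its cluster. This gives a BLD-map, but it adds infinitely many $1$-handles to the domain. Finally we remove the handles by surgeries which can be performed on the branch locus.

The cancellation is a local form of Alexander's construction of branched coverings \cite{Al}. The surgery is the classical one of Montesinos \cite{Mo}. Deformations of maps to branched coverings in dimension three are due to Edmonds \cite{Ed} and Berstein--Edmonds \cite{BE}, who also rely on transpositions and a third sheet. The viewpoint behind \eqref{eq:pos} is that of uniformly finite homology \cite{BW}, and our clusters are a one-scale version of Christ's cubes \cite{Ch}.

\medskip
Section \ref{sec:prelim} contains conventions and the approximation. Section \ref{sec:fibers} treats the degree along the fibers, Section \ref{sec:cancel} the cancellation, and Section \ref{sec:handles} the surgeries. The main results are deduced in Section \ref{sec:proofs}.

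\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:handles}, $X$ and $M$ are as in Theorem \ref{thm:general}. We write $Y=\widetilde M$ and $\Gamma=\pi_1(M)$, and we denote the given map by $F_0\colon X\to Y$. The distance between two simplices is the distance between their barycenters.

By Stokes' theorem, \eqref{eq:pos} is preserved, with a new constant $C$, if $F^*\vol$ changes by the differential of a bounded form. Hence it is preserved under Lipschitz homotopies $X\times[0,1]\to Y$. If $h\colon M\to N$ is a smooth map of positive degree, then $h^*\vol_N=a\vol_M+d\beta$ with $a>0$. Thus \eqref{eq:pos} is also preserved by composition with $h$, and it does not depend on the metric of $M$.

By Nash's theorem \cite[Chapter 14]{BCR}, we may assume that $M\subset\R^m$ is a smooth semialgebraic submanifold. The nearest point projection $\Pi$ onto $M$ is then semialgebraic. Projecting a fine inscribed polyhedron \cite{Mu} gives a triangulation of $M$ which is both smooth and semialgebraic. We use its PL structure on $M$ and $Y$. The PL and Riemannian metrics are bi-Lipschitz equivalent.

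\subsection{Finite type}

Consider a structure on $X$ made of subdivisions, PL maps to $Y$ and labels from finite sets. It has \emph{finite type} if, for every $r$, its restrictions to the $r$-neighborhoods of vertices fall into finitely many classes under simplicial isomorphisms and the action of $\Gamma$. A PL map is \emph{positive} if it is non-degenerate and sense-preserving on each $n$-simplex of some subdivision. A positive map of finite type is a BLD-map.

We repeatedly use the following procedure. A choice has to be made at each member of a finite type family of sites, and the choice involves only the data within a distance $r$ fixed in advance. We color the sites with finitely many colors, so that sites of one color are more than $10r$ apart. We treat one color at a time, and we make the same choice at sites with isomorphic data. The result again has finite type. We call such choices \emph{local}.

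\subsection{Approximation}

\begin{lemma}\label{lem:approx}
There are a subdivision of $X$, with at most $\nu$ $n$-simplices at each vertex, and a constant $\Lambda$ with the following property. For every $R^*$ there is a map $F\colon X\to Y$ such that:
\begin{enumerate}
\item $F$ is joined to $F_0$ by a $\Lambda$-Lipschitz homotopy;
\item $F$ is a smooth $\Lambda$-bi-Lipschitz embedding on each simplex, and the image of the simplex has diameter less than $1$;
\item if $y\in Y$ and $S$ is a set of $n$-simplices of diameter at most $R^*$, then $y\in F(\partial\sigma)$ for at most $n^2\nu$ simplices $\sigma\in S$;
\item there are homeomorphisms $a$ of $X$ and $b$ of $Y$, each mapping every simplex onto itself, such that $b\circ F\circ a$ is PL and of finite type.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar F_0$ be the projection of $F_0$ to $M$. Take an edgewise (Freudenthal) subdivision of $X$ so fine that $\bar F_0$ maps stars to sets of diameter less than $\delta$. Its valence has a bound $\nu$ independent of $\delta$. We fix a small $\theta=\theta(n,\nu)>0$, and then a much smaller $\delta$.

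Enumerate the vertices $v$ of $X$, and choose successively points $q_v\in M$ within distance $\delta$ of $\bar F_0(v)$. We require that, for every simplex containing $v$, the point $q_v$ has distance at least $\theta\delta$ from the affine span of the points already chosen for that simplex. These spans have dimension at most $n-1$. Their $2\theta\delta$-neighborhoods therefore cover only a small part of a $\delta$-ball in $M$. Hence the $q_v$ can be chosen, even from a fixed finite $\theta\delta$-dense set.

The affine $n$-simplices spanned by the $q_v$ have diameter at most $3\delta$ and volume at least $(\theta\delta)^n/n!$. For small $\delta$ they are nearly tangent to $M$, so $\Pi$ embeds them. The same is true after a sufficiently small perturbation of the vertices.

Now let $R^*$ be given. Color the vertices of $X$ with finitely many colors so that, in each set of $n$-simplices of diameter at most $R^*$, all vertices have different colors. Label $v$ by its color and by $q_v$. The labels of the simplices of $X$ form a finite complex $P$, and the labeling is a non-degenerate simplicial map $\lambda\colon X\to P$. Place each vertex of $P$ at a point of $M$ very close to its point $q_v$, extend affinely, and compose with $\Pi$. This gives a semialgebraic map $g\colon P\to M$. Let $F$ be the lift of $g\circ\lambda$ close to $F_0$. Then (1) and (2) hold with $\Lambda$ independent of $R^*$.

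Fix $y\in M$ and a simplex $\tau$ of $P$ of dimension at most $n-1$. The image of a point of $\tau$ depends submersively on the positions of the vertices of $\tau$. Hence the positions for which $y\in g(\tau)$ form a set of codimension at least one. For $n+1$ disjoint simplices the codimension is at least $n+1$. Since $y$ has $n$ parameters, for generic positions no $n+1$ disjoint simplices of dimension at most $n-1$ have a common image point. In (3), take a maximal disjoint family of proper faces of members of $S$ whose images contain $y$. It has at most $n^2$ vertices, and every simplex counted in (3) contains one of them. This proves (3).

For (4), triangulate $M$ semialgebraically, compatibly with its simplices and with the images of the simplices of $P$ \cite[Chapter 9]{BCR}. Since $g$ is injective on simplices, this triangulation pulls back, after a barycentric subdivision, to a triangulation of $P$ in which $g$ is simplicial. Compact polyhedra which are semialgebraically homeomorphic are PL homeomorphic \cite{SY}. So every old simplex of $P$ or $M$ is a PL ball in the new triangulation. Coning over the skeleta gives PL homeomorphisms between the old and new triangulations which respect the old simplices. They induce $a$ and $b$.
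\end{proof}

\section{The degree along the fibers}\label{sec:fibers}

In this section $F$ is any map given by Lemma \ref{lem:approx}. All constants are independent of $R^*$. In particular, this applies to the constants with which $F$ satisfies \eqref{eq:pos}.

Each $n$-simplex is positive or negative according to the orientation of its image. We call $y\in Y$ \emph{regular} if it does not lie over the image under $g$ of the $(n-1)$-skeleton of $P$. For a finite set $S$ of $n$-simplices, let $\deg(S,y)$ be the sum of the signs of those $\sigma\in S$ with $y\in F(\sigma)$. For $z\in Y$, the \emph{thickened fiber} $\cS_z$ is the set of $n$-simplices whose images meet the open ball $B(z,3)$. For $S\subset\cS_z$, let $\partial_RS$ be the set of members of $\cS_z\setminus S$ within distance $R$ of $S$.

\subsection{Weighted degrees}

An \emph{$\eps$-weight} is an integrable function $\eta>0$ on $X$ such that $\log\eta$ is $\eps$-Lipschitz, where $\eps\le1$. By a cutoff argument, \eqref{eq:pos} and Stokes' theorem apply to such weights. For regular $y$ and for $z\in Y$, put
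\[
u(y)=\sum_{x\in F^{-1}(y)}\operatorname{sign}J_F(x)\,\eta(x),\qquad m(z)=\sum_{\sigma\in\cS_z}\int_\sigma\eta .
\]
The function $u$ is continuous on the regular set, and $\int_X\eta\,F^*(\varphi\vol)=\int_Y\varphi u$ for bounded $\varphi$. For regular $y,y'\in B(z,3)$ we have
\begin{equation}\label{eq:osc}
|u(y)|\le Cm(z),\qquad |u(y)-u(y')|\le C\eps\,m(z).
\end{equation}
The first estimate holds because $F$ is injective on simplices. For the second, move a small bump $n$-form of integral one from $y$ to $y'$ along a path through $z$. The difference of the initial and final forms is $d\alpha$, where $\alpha$ is supported in $B(z,3)$ and $\|\alpha\|_1\le C$. Since $F$ is bi-Lipschitz on simplices,
\[
\Big|\int_X\eta\,F^*d\alpha\Big|\le C\eps\int_X\eta\,(|\alpha|\circ F)\le C\eps\,m(z).
\]
Letting the bump shrink gives the claim.

\begin{lemma}\label{lem:weighted}
There are $\eps_0,c_0>0$ such that, for every $\eps_0$-weight, every $z\in Y$ and every regular $y\in B(z,3)$, we have $u(y)\ge c_0m(z)$.
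\end{lemma}

\begin{proof}
Let $\eta$ be an $\eps$-weight. For a small $\kappa>0$ put
\[
H(w)=\int_X\eta(x)\,e^{-\kappa d(F(x),w)}\,dx .
\]
Then $H$ is continuous, positive and bounded, and $m\le CH$. Apply \eqref{eq:pos} to the integrand of $H(w)$. If $\kappa$ and $\eps$ are small, we obtain
\begin{equation}\label{eq:avg}
\int_Y e^{-\kappa d(y',w)}u(y')\,dy'\ge\frac c2H(w)\qquad\text{for all }w\in Y .
\end{equation}
We fix such a $\kappa$.

Given $z$, choose $w$ which maximizes $e^{-\kappa d(z,w)/2}H(w)$. Then $H(w)\ge H(z)$, and $H(w')\le e^{\kappa d(w,w')/2}H(w)$ for all $w'$. Let $y\in B(w,3)$ and $y'$ be regular, and put $t=d(w,y')$. Summing \eqref{eq:osc} along a geodesic gives
\begin{equation}\label{eq:chain}
|u(y')-u(y)|\le C\eps(1+t)e^{\kappa t/2}H(w).
\end{equation}
Since $Y$ has polynomial growth, we may integrate this against $e^{-\kappa t}$. By \eqref{eq:avg} we get $u(y)\ge2c_1H(w)$ for a constant $c_1>0$, provided that $\eps$ is small.

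For any $T$, it now follows from \eqref{eq:chain} that
\begin{equation}\label{eq:lower}
u\ge c_1H(w)\quad\text{at the regular points of }B(w,T+3),
\end{equation}
provided that $\eps\le\eps(T)$. By the first estimate in \eqref{eq:osc}, this implies $H(w')\ge c_2H(w)$ whenever $d(w,w')\le T$. Here $c_2>0$ is independent of $T$.

Choose $T$ with $c_2e^{\kappa T/2}>1$, and let $\eps_0=\eps(T)$. If $d(z,w)>T$, then moving $w$ a distance $T$ towards $z$ would increase the maximized quantity. Hence $d(z,w)\le T$. Now \eqref{eq:lower} gives $u\ge c_1H(z)\ge c_0m(z)$ on $B(z,3)$.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $s=d-k$. There is $r_0$ such that, for $\sigma_0\in\cS_z$ and $r\ge r_0$, the number of members of $\cS_z$ within distance $r$ of $\sigma_0$ is comparable to $r^s$.
\end{lemma}

\begin{proof}
Let $L\ge1/\eps_0$ and $\eta=e^{-d(\cdot,x_0)/L}$, where $x_0$ is the barycenter of $\sigma_0$. By \eqref{eq:osc} and Lemma \ref{lem:weighted}, $u$ is comparable to $m$, and $\log u$ oscillates by at most $C/L$ on every ball of radius $3$. Hence, for each fixed $A$, the function $m$ is comparable to $m(z)$ on $B(z,AL)$, uniformly in $L$.

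We have $\int_Ym\le C\int_X\eta\le CL^d$. On the other hand, $F$ maps $B(x_0,L)$ into $B(z,AL)$ for a fixed $A$, so $\int_{B(z,AL)}m\ge cL^d$. Since $Y$ has growth order $k$, it follows that
\[
cL^s\le\sum_{\sigma\in\cS_z}e^{-d(\sigma,\sigma_0)/L}\le CL^s .
\]
This gives the upper bound. Using the upper estimate for $2L$, we see that the terms with $d(\sigma,\sigma_0)>A'L$ contribute at most $Ce^{-A'/2}L^s$. For a large fixed $A'$, this gives the lower bound.
\end{proof}

\subsection{Clusters}

\begin{prop}\label{prop:clusters}
For all $R$ and $D$ there is $R'$ with the following property. Every $\cS_z$ has a partition into sets $S$ of diameter at most $R'$ such that
\[
\deg(S,y)\ge|\partial_RS|+D\qquad\text{for all regular }y\in B(z,3).
\]
\end{prop}

\begin{proof}
Let $t\ge R$, and let $L$ be much larger than $t$. Take a maximal $L$-separated family $\sigma_1,\sigma_2,\dots$ in $\cS_z$. By Lemma \ref{lem:regular} and averaging, there are radii $r_j\in[L/4,L/3]$ and $r_j'\in[L,2L]$ such that at most $CtL^{s-1}$ members of $\cS_z$ have their distance to $\sigma_j$ within $t$ of $r_j$ or $r_j'$.

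The balls $B(\sigma_j,r_j)$ are disjoint. We put the members of $\cS_z$ lying in $B(\sigma_j,r_j)$ into $S_j$. Each remaining member goes into $S_j$ for the least $j$ such that it lies in the closed ball $B(\sigma_j,r_j')$. Every $S=S_j$ has diameter at most $4L$, and $|S|\ge cL^s$. Two simplices in different classes are separated by one of the chosen spheres, and only boundedly many of these spheres come near $S$. Therefore
\[
|\partial_tS|\le C(t/L)|S| .
\]

Apply Lemma \ref{lem:weighted} to $\eta=\exp(-\eps_0\dist(\cdot,\bigcup S))$, which equals $1$ on the simplices of $S$. Only members of $\cS_z$ contribute to $u(y)$, so
\[
\deg(S,y)\ge c|S|-|\partial_tS|-C|S|\sum_{r\ge t}r^de^{-\eps_0r}.
\]
Choose $t$ so that the last term is at most $c|S|/2$. Since $s>0$, we may then choose $L$ so that $2|\partial_tS|+D\le c|S|/2$.
\end{proof}

\section{Cancellation of the negative simplices}\label{sec:cancel}

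\subsection{Choice of the constants}

Take a $\Gamma$-invariant, locally finite, $1$-dense set $Z\subset Y$. Color it with colors $1,\dots,q$ so that the sets $U_z=B(z,2)$ of any one color are disjoint. Put
\[
D=n^2\nu+n2^n+3^n .
\]
Let $R_0=1$, and let $R_i\ge R_{i-1}$ be given by Proposition \ref{prop:clusters} for $R=R_{i-1}$ and $D$. These numbers do not depend on $R^*$. We may therefore put $R^*=3R_q$ and fix $F$ as in Lemma \ref{lem:approx}.

For each $z\in Z$ of color $i$, partition $\cS_z$ into \emph{clusters} of diameter at most $R_i$ as in Proposition \ref{prop:clusters}. For each negative simplex $\sigma$, choose $z(\sigma)\in Z$ with $F(\sigma)\subset U_{z(\sigma)}$.

Let $S$ be a cluster of such a $z$, and let $y\in U_z$ be arbitrary. Denote by $N^+(S,y)$ the number of positive $\sigma\in S$ with $y\in\inter F(\sigma)$, and by $N^-(S,y)$ the number of negative $\sigma\in S$ with $y\in F(\sigma)$. Comparing $y$ with a nearby regular point and using Lemma \ref{lem:approx}(3), we obtain
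\begin{equation}\label{eq:surplus}
N^+(S,y)-N^-(S,y)\ge|\partial_{R_{i-1}}S|+n2^n+3^n .
\end{equation}

We now replace $F$ by $b\circ F\circ a$ and $U_z$ by $b(U_z)$, keeping the sets $\cS_z$ and the clusters. This preserves the signs of the simplices and \eqref{eq:surplus}, and it moves $F$ by a bounded distance. From now on $F$ is PL. Together with the clusters, it has finite type.

\subsection{Bricks and partners}

\begin{lemma}\label{lem:bricks}
The negative simplices can be cut into convex $n$-dimensional polytopes, called bricks, with the following property. Each brick $\beta\subset\sigma$ has a partner, which is a positive simplex $\sigma'$ within distance $R_q$ of $\sigma$ with $F(\beta)\subset\inter F(\sigma')$. Different bricks with the same partner have disjoint images. These data have finite type.
\end{lemma}

\begin{proof}
We work in $q$ rounds. In round $i$ we treat, by local choices, the negative simplices $\sigma$ for which $z=z(\sigma)$ has color $i$. The partners of the bricks of $\sigma$ will lie in the cluster $S\subset\cS_z$ containing $\sigma$.

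The bricks of $\sigma$ will be cut out by a fine cubical grid in affine coordinates on $\sigma$. Let $W_\sigma$ be the image under $F$ of the grid hyperplanes in $\sigma$. We maintain the following condition:
\begin{itemize}
\item[($*$)] for any $j$ distinct treated simplices with mutual distances at most $R^*$, the intersection of their sets $W_\sigma$ has dimension at most $n-j$. In particular, it is empty for $j>n$.
\end{itemize}
Whatever the mesh of a new grid is, a generic translation of the grid preserves ($*$).

Suppose that $\sigma$ is to be treated, and let $y\in F(\sigma)$. Call a positive $\sigma'\in S$ \emph{free at $y$} if $y\in\inter F(\sigma')$ and $y$ is not in the image of a brick already assigned to $\sigma'$. We claim that at least $3^n$ simplices are free at $y$.

Consider a brick which is already assigned to a member of $S$ and whose image contains $y$. It lies in a negative simplex $\sigma_1\in\cS_z$. If $\sigma_1$ was treated in an earlier round, then it is within distance $R_{i-1}$ of the partner, so $\sigma_1\in S\cup\partial_{R_{i-1}}S$. If it was treated in round $i$, then $z(\sigma_1)=z$, because the sets $U_z$ of one color are disjoint. In that case $\sigma_1\in S$.

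The simplex $\sigma_1$ has only one brick over $y$, unless $y\in W_{\sigma_1}$, and it never has more than $2^n$. By ($*$), the exception occurs for at most $n$ simplices. The number of bricks in question is thus at most
\[
N^-(S,y)+|\partial_{R_{i-1}}S|+n2^n,
\]
and the claim follows from \eqref{eq:surplus}.

Being free is an open condition on $y$. By compactness, if the grid is fine enough, then for each brick of $\sigma$ there are $3^n$ simplices which are free at all points of its image. Each brick meets fewer than $3^n$ other bricks of $\sigma$. We can therefore choose the partners one after another so that bricks which meet have different partners. Since $F$ is injective on $\sigma$, bricks which do not meet have disjoint images.
\end{proof}

\subsection{The domain with handles}

To \emph{add a handle} to $X$ is to remove the interiors of two disjoint PL $n$-balls and to identify their boundaries so that the result is oriented. We call the resulting sphere the \emph{neck} of the handle.

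\begin{prop}\label{prop:handles}
There are a manifold $X'$, obtained from $X$ by adding a finite type family of handles on disjoint balls, and a positive map $G\colon X'\to Y$ of finite type. The two balls of each handle are at uniformly bounded distance from each other, and $G$ is at bounded distance from $F_0$ outside the balls.
\end{prop}

\begin{proof}
For a brick $\beta$ with partner $\sigma'$, let $\beta'\subset\inter\sigma'$ be the PL ball with $F(\beta')=F(\beta)$. These balls are pairwise disjoint. Choose pairwise disjoint regular neighborhoods $V_\beta\subset\inter\sigma'$ of them.

Remove $\inter\beta$ and $\inter\beta'$ for all bricks, and glue $\partial\beta$ to $\partial\beta'$ by $(F|\sigma')^{-1}\circ F$. The map $F$ descends to a map $G$ on the resulting space $X'$.

The shell $V_\beta\setminus\inter\beta'$ is PL homeomorphic to $\beta$ minus the interior of a smaller ball $A_\beta\subset\inter\beta$, by a homeomorphism which extends the gluing map. Hence $X'$ is obtained from $X$ by adding one handle on each pair $A_\beta,V_\beta$. The orientations agree, because the map $\beta\to\beta'$ reverses orientation. Every $n$-cell of $X'$ is a part of a positive simplex, so $G$ is positive.
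\end{proof}

\section{Removal of the handles}\label{sec:handles}

Let $G\colon X'\to Y$ be as in Proposition \ref{prop:handles}. Since $G$ has finite type, we may subdivide so that it is simplicial with respect to a $\Gamma$-invariant triangulation of $Y$, and $X'$ still has bounded valence. Since $G$ is positive, it induces a covering map between the dual graphs. Around each $(n-2)$-simplex it is a winding map of some order $j\ge1$.

For each handle we choose a loop $t$ of bounded length which crosses its neck once, transversally, and misses the other necks. We will modify $G$ so as to perform surgery on all these loops.

\subsection{Simple branching}

Let $e$ be an $(n-2)$-simplex of $X'$ of order $j\ge2$. Take a small $(n-2)$-simplex $e_0\subset\inter G(e)$, and let $\Delta$ be a small transverse PL disk centered at the barycenter of $e_0$. The join $\partial e_0*\Delta$ is an $n$-ball in the open star of $G(e)$, and it misses the dual graph.

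On the component of its preimage which meets $e$, the map $G$ is the join of the identity of $\partial e_0$ with a $j$-fold winding map onto $\Delta$. Replace the winding map by a PL branched covering with the same boundary values and with $j-1$ simple critical points. We choose the critical values $p$ to be distinct and different from the center. We call the open cones $(\partial e_0*p)\setminus\partial e_0$ the \emph{simple disks} of $e$.

We do this for every such $e$, by local choices. Given a parameter $\rho$, we arrange that the balls $\partial e_0*\Delta$ are disjoint for any two simplices $e$ at distance at most $3\rho$. The result is a positive map $G_1$ of finite type. Its branch values lie in a locally finite polyhedron $B\subset Y$ of codimension two, and paths in $Y\setminus B$ lift uniquely.

A \emph{step} is an edge of the dual graph of $Y$, or a path in the open star of an $(n-2)$-simplex. Every lift of a step under $G_1$ has diameter bounded independently of $\rho$.

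\begin{lemma}\label{lem:loops}
For sufficiently large $\rho$ the following holds for every handle. Let $\Omega$ be the open $\rho$-neighborhood of its loop $t$. There is a path $\alpha$ in $Y$, meeting $B$ only at its ends, with two distinct lifts in $\Omega$ which have the same endpoints. These endpoints are simple branch points over simple disks, and the loop formed by the two lifts is freely homotopic to $t$ in $\Omega$.
\end{lemma}

\begin{proof}
In this proof, ``bounded'' means bounded independently of the handle and of $\rho$. We only lift paths with a bounded number of steps, starting at bounded distance from $t$. We choose $\rho$ so large that all these lifts stay in $\Omega$, and so that $\Omega$ has diameter at most $3\rho$.

The manifold $X'$ has growth order $d$, and $Y$ has growth order $k<d$. By the pigeonhole principle, there are three distinct $n$-simplices at bounded distance from $t$ with the same image. Let $y$ be the barycenter of this image, and let $x_0,x_1,x_2$ be its preimages in the three simplices.

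Let $\widetilde\Omega$ be the universal cover of $\Omega$. Join $x_0$ to $x_1$, to $x_2$ and to $t$ by paths of bounded length. This determines lifts $\tilde x_0,\tilde x_1,\tilde x_2\in\widetilde\Omega$ and a deck transformation $\gamma$ representing $t$.

Two points of $\widetilde\Omega$ over $y$ are \emph{linked} if there is a path from $y$ to a simple disk, otherwise missing $B$, whose lifts from these two points arrive along the two sheets of one simple branch point over that disk. The \emph{type} of a point over $y$ is its projection to $\Omega$. Linked points have different types.

\smallskip
\emph{Step 1. Two points over $y$ which are joined by a path of bounded length are joined by a bounded chain of links, each with a bounded number of steps.}

We may take the path in the dual graph. Its image is a closed edge path in the dual graph of $Y$. The dual $2$-complex of $Y$ is simply connected and cocompact. Hence, up to backtracking, this closed path is a product of boundedly many loops of the following form: follow a bounded edge path, circle an $(n-2)$-simplex, and return.

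Suppose that such a loop takes $x$ to $x'\ne x$. Then the lifts of its edge path from $x$ and $x'$ end on two sheets around one $(n-2)$-simplex $e$. The transpositions belonging to the simple disks of $e$ act transitively on these sheets, and the number of sheets is bounded. Carrying the sheets back along the edge path gives a bounded chain of links from $x$ to $x'$.

\smallskip
\emph{Step 2. If $x$ is linked to $x'$, $x'$ is linked to $x''$, and $x$ and $x''$ have different types, then $x$ is linked to $x''$.}

Follow the path of the first link until just before its end, circle the simple disk, and return. This loop takes $x$ to $x'$. Over the end of the path there is only one branch point in $\Omega$, by the choice of the balls $\partial e_0*\Delta$. Its two sheets correspond to the types of $x$ and $x'$. Since $x''$ has a third type, the loop fixes $x''$. This loop, followed by the path of the second link, links $x$ to $x''$. The number of steps remains bounded.

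\smallskip
\emph{Step 3. Both $\tilde x_0$ and $\gamma\tilde x_0$ are linked to $\tilde x_1$.}

By Step 1, there is a connected graph of links, with a bounded number of vertices, which contains $\tilde x_0$, $\gamma\tilde x_0$, $\tilde x_1$ and $\tilde x_2$. Add edges by the rule of Step 2 as long as possible. This takes a bounded number of operations. We claim that any two vertices $v,v'$ of different types are then adjacent.

If they are not, a shortest path from $v$ to $v'$ alternates between their two types. Let $E$ be the component containing this path in the subgraph spanned by the vertices of these two types. The graph is connected and has at least three types, so some vertex $w$ of a third type is adjacent to $E$. By the rule, $w$ is adjacent to every vertex of $E$. Applying the rule to $v,w,v'$ gives a contradiction.

\smallskip
Let $\alpha_1$ and $\alpha_2$ be the paths of the two links in Step 3, and put $\alpha=\alpha_1^{-1}\alpha_2$. The lifts of $\alpha$ through $x_0$ and $x_1$ have the same endpoints, and the loop which they form represents $\gamma^{\pm1}$. We orient it so that it represents $\gamma$.
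\end{proof}

\subsection{Surgery}

\begin{prop}\label{prop:final}
There is a positive map $X\to Y$ of finite type at bounded distance from $F_0$.
\end{prop}

\begin{proof}
Index the handles by $i$, and take $t_i$, $\Omega_i$ and $\alpha_i$ as in Lemma \ref{lem:loops}. All choices below are local. By general position, moving endpoints within the simple disks if necessary, we may assume that each $\alpha_i$ is an embedded PL arc, and that $\alpha_i\cap\alpha_j=\emptyset$ whenever $i\ne j$ and $\Omega_i$ meets $\Omega_j$. The two lifts of $\alpha_i$ form an embedded circle $c_i$, and these circles are disjoint. We may also assume that the $t_i$ are embedded and disjoint from each other and from all the $c_j$.

Let $N_i$ be a thin regular neighborhood of $\alpha_i$, and let $T_i$ be the component of $G_1^{-1}(N_i)$ containing $c_i$. We may take the $T_i$ disjoint. The map $T_i\to N_i$ is the double cover of an $n$-ball branched along two standard $(n-2)$-disks, one at each end of $\alpha_i$.

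We describe this cover by a model. Let $\iota$ be the involution of $D^2\times D^{n-1}$ which reflects one coordinate in each factor, where the disks are cubes. It preserves both parts of the decomposition
\[
\partial(D^2\times D^{n-1})=(S^1\times D^{n-1})\cup(D^2\times S^{n-2}).
\]
The quotient of the whole sphere is a PL $n$-sphere. The quotient of $S^1\times D^{n-1}$ is a PL ball, and the quotient map is the double cover branched along two standard disks. We identify this quotient map with $T_i\to N_i$. The quotient of $D^2\times S^{n-2}$ is the complementary ball. By coning, we identify it with $N_i$ as well, using the same identification on the boundary.

Thus $G_1|\partial T_i$ extends to a branched double cover $D^2\times S^{n-2}\to N_i$. Replace every $T_i$ by $D^2\times S^{n-2}$ and use these extensions. We obtain a positive map $G_2\colon X''\to Y$ of finite type, where $X''$ is the result of surgery on all the circles $c_i$.

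It remains to identify $X''$. Since $n\ge4$, the homotopy from $c_i$ to $t_i$ in $\Omega_i$ can be made disjoint from all $c_j$ and $t_j$ with $j\ne i$. In a PL manifold of dimension at least four, homotopic embedded circles are ambient isotopic, by an isotopy with compact support \cite[Chapter 5]{RS}. So there is a PL homeomorphism, supported in $\Omega_i$, which takes $c_i$ to $t_i$ and fixes the other circles. Applying these homeomorphisms one color at a time, we identify $X''$ with the result of surgery on all the $t_i$, with some framings.

The circle $t_i$ crosses the $i$th neck exactly once and misses the other necks. By the handle cancellation lemma \cite[Chapter 6]{RS}, surgery on $t_i$, with any framing, undoes the addition of the $i$th handle. The cancellation takes place in a regular neighborhood of the union of $t_i$ and the neck, and these neighborhoods can be taken disjoint. We obtain a sense-preserving PL homeomorphism $X\to X''$ of finite type which moves points a bounded distance. Its composition with $G_2$ is the required map.
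\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:general}}

The map of Proposition \ref{prop:final} is positive and has finite type. Its derivative is therefore bounded above, and its Jacobian is bounded below by a positive constant. Hence it is a BLD-map. \qed

\subsection{Proof of Theorem \ref{thm:main}}

A BLD-map clearly satisfies \eqref{eq:cubes}. Conversely, let $F\colon\R^n\to M$ be Lipschitz and satisfy \eqref{eq:cubes}.

Let $\chi$ be the normalized characteristic function of $[0,R]^n$. For compactly supported Lipschitz $\eta\ge0$, condition \eqref{eq:cubes} gives $\int(\eta*\chi)J_F\ge c\int\eta$. Since $J_F$ is bounded and $\|\eta-\eta*\chi\|_1\le CR\|\nabla\eta\|_1$, we obtain \eqref{eq:pos}. Conversely, \eqref{eq:pos} implies \eqref{eq:cubes} for large $R$, by testing with cutoff functions of cubes.

Testing with cutoff functions of balls shows that $M$ is elliptic in the sense of \eqref{eq:gromov}. Therefore $\pi_1(M)$ is virtually $\Z^k$ for some $k\le n$; see \cite[2.42]{Gr} and \cite{MP}.

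If $n\ge4$ and $k<n$, we apply Theorem \ref{thm:general} to a lift of $F$, with a periodic triangulation of $\R^n$ and $d=n$.

If $n\ge5$ and $k=n$, then $M$ is aspherical by a theorem of Gromov \cite[2.45]{Gr}. So $M$ is finitely covered by a homotopy torus. In dimensions at least five, every PL homotopy torus has a finite cover PL homeomorphic to $T^n$ \cite[Section 15A]{Wa}. The covering map $\R^n\to M$ obtained in this way is a BLD-map.

If $n\le3$, the classification of surfaces and the geometrization theorem show that $M$ is finitely covered by $S^2$, $T^2$, $S^3$, $S^2\times S^1$ or $T^3$. Each of these is the image of a torus under a PL branched covering. \qed

\subsection{Proof of Corollary \ref{cor:main}}

Let $f\colon\R^n\to M$ be a BLD-map. For (1), let $h\colon M\to N$ be a smooth map of non-zero degree. If $\deg h>0$, then $h\circ f$ has uniformly positive degree, as noted in Section \ref{sec:prelim}. If $\deg h<0$, we first compose $f$ with a reflection of $\R^n$. In both cases Theorem \ref{thm:main} applies.

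For (2), the product of two BLD-maps is Lipschitz and has Jacobian bounded below. It is therefore itself a BLD-map; this part does not need Theorem \ref{thm:main}. \qed

\medskip
As an illustration, consider the manifolds $(T^{n-j}\times S^j)\#\Sigma$, where $n\ge4$, $2\le j\le n-1$, and $\Sigma$ is a simply connected rational homology $n$-sphere. Manin and Prywes \cite{MP} proved that they are elliptic and asked whether they are quasiregularly elliptic. They are BLD-elliptic.

Indeed, by Serre's theorem there is a map $S^n\to\Sigma$ of some degree $\ell>0$. Let $\Sigma_0$ be $\Sigma$ with an open ball removed. Since $\Sigma_0$ is simply connected, we obtain a map $(D^n,\partial D^n)\to(\Sigma_0,\partial\Sigma_0)$ of degree $\ell$. Now take the winding map of order $\ell$ on $S^j$, times the identity of $T^{n-j}$. The preimage of a small ball around a branch value is a single ball, and the map on its boundary has degree $\ell$. By Hopf's theorem the two maps can be glued, giving a map $T^{n-j}\times S^j\to(T^{n-j}\times S^j)\#\Sigma$ of degree $\ell$. The domain is BLD-elliptic, so Corollary \ref{cor:main}(1) applies.

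\end{document}
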